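\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amssymb,mathtools}
\usepackage[unicode]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Spectral multipliers at the critical index]{A characterization of spectral multipliers and summability at the critical index on M\'etivier groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

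\begin{abstract}
We characterize the $L^p$-spectral multipliers of sub-Laplacians on M\'etivier groups whose center has dimension at least two, in a range $1<p<p_*$, where $p_*\to2$ as the dimension grows. On every M\'etivier group, including the Heisenberg groups, we prove the Mikhlin--H\"ormander theorem at the critical regularity $d\,|1/p-1/2|$. We also show that, in the Stein--Tomas range of the first layer, the Bochner--Riesz means are bounded on $L^p$ at the critical index itself, which is false for the Euclidean Laplacian.
\end{abstract}

\subjclass[2020]{42B15, 22E25, 22E30, 43A85}
\keywords{M\'etivier group, sub-Laplacian, spectral multiplier, Bochner--Riesz means, critical index}

\maketitle

\section{Introduction}

\subsection{Radial multipliers and Bochner--Riesz means}

Let $\Delta$ be the Laplacian on $\R^d$. A classical problem asks for which functions $F$ the operator $F(\sqrt{-\Delta})$ is bounded on $L^p$. In high dimensions it has an explicit answer. Fix $\eta\in C_c^\infty(1/2,2)$ with $\sum_{k\in\Z}\eta(2^k\lambda)=1$ for $\lambda>0$. Put
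\[
\gamma=\Big|\frac1p-\frac12\Big|,\qquad I_0=[-2,2],\qquad I_j=\{t\in\R:2^{j-1}\le|t|\le2^{j+1}\}\quad(j\ge1),
\]
and, for $1<p<2$ and $1\le r\le\infty$,
\begin{equation}\label{eq:norm}
[F]_{p,r}=\sup_{s>0}\Big\|\Big(2^{j(d-1)\gamma}\,\big\|\widehat{\eta F(s\,\cdot\,)}\big\|_{L^p(I_j)}\Big)_{j\in\N}\Big\|_{\ell^r}.
\end{equation}
Heo, Nazarov and Seeger \cite{HNS} proved that
\begin{equation}\label{eq:HNS}
\|F(\sqrt{-\Delta})\|_{p\to p}\sim[F]_{p,p}\quad\text{for }1<p<\frac{2(d-1)}{d+1};
\end{equation}
see \cite{GS} for this form of their condition. For the Bochner--Riesz multiplier $(1-\lambda^2)_+^\delta$ of critical index $\delta=d\gamma-1/2$, the sequence in \eqref{eq:norm} is bounded but does not decay. The corresponding operator is unbounded on $L^p(\R^d)$, as Herz \cite{Herz} showed, and one can only hope for weak type bounds \cite{Ch87,Tao}.

Now let $L$ be a sub-Laplacian on a stratified group of topological dimension $d$ and homogeneous dimension $Q$. Christ \cite{Ch91} and Mauceri and Meda \cite{MaMe} proved a Mikhlin--H\"ormander theorem for $L$ under regularity $s>Q/2$. On Heisenberg and related groups, M\"uller and Stein \cite{MuSt} and Hebisch \cite{He} lowered this to $s>d/2$. Regularity $s\ge d\gamma$ is always necessary for $L^p$-bounds \cite{MMN}.

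Results that are sharp for an individual $p>1$ are more recent, since the Stein--Tomas theorem fails on the Heisenberg group \cite{Mu90}. Niedorf \cite{Ni23} proved restriction type estimates on all two-step groups. He deduced in \cite{Ni24} that $L^2$-Sobolev regularity $s>d\gamma$ suffices on M\'etivier groups with center of dimension $d_2$ when $1<p\le2(d_2+1)/(d_2+3)$, with a smaller range for two exceptional pairs of dimensions. M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} obtained the same conclusion on Heisenberg groups for $1<p\le2(d+1)/(d+4)$. These theorems give Bochner--Riesz summability for $\delta>d\gamma-1/2$. Among the open problems in \cite{MNSS} are larger ranges for M\'etivier groups, endpoint bounds, and local smoothing. We know of no earlier necessary and sufficient condition like \eqref{eq:HNS} for a non-elliptic sub-Laplacian.

\subsection{Statement of the main results}

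Let $G$ be a two-step stratified Lie group with Lie algebra $\g_1\oplus\g_2$. Choose bases $X_1,\dots,X_{d_1}$ of $\g_1$ and $U_1,\dots,U_{d_2}$ of $\g_2$, and declare them orthonormal. We write $d=d_1+d_2$, $Q=d_1+2d_2$, and
\[
L=-(X_1^2+\dots+X_{d_1}^2).
\]
For $\mu\in\g_2^*$, define $J_\mu$ by $\langle J_\mu x,x'\rangle=\mu([x,x'])$. We assume throughout that $G$ is a \emph{M\'etivier group}, that is, $J_\mu$ is invertible for all $\mu\ne0$. Let
\[
p_*=\min\Big\{\frac{2(d_1-1)}{d_1+1},\ \frac{2(d_1-d_2+1)}{d_1-d_2+2}\Big\}.
\]
By the Radon--Hurwitz bound on $d_2$ (see \cite{Ni24}), the first term is the minimum unless $(d_1,d_2)$ is $(8,6)$ or $(8,7)$. Moreover, $d_2\ge2$ forces $d_1\ge4$, and then $p_*>1$.

\begin{theorem}\label{thm:char}
Suppose that $d_1\ge4$ and $1<p<p_*$. Let $F$ be a bounded Borel function.
\begin{enumerate}
\item If $d_2\ge2$, then $F(\sqrt L)$ is bounded on $L^p(G)$ if and only if $[F]_{p,\infty}<\infty$, and
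\[
\|F(\sqrt L)\|_{p\to p}\sim[F]_{p,\infty}.
\]
\item If $d_2=1$, then $[F]_{p,\infty}\lesssim\|F(\sqrt L)\|_{p\to p}\lesssim[F]_{p,1/\gamma}$.
\end{enumerate}
\end{theorem}

Thus the $\ell^p$-sum in \eqref{eq:HNS} is replaced by a supremum. Since $p<1/\gamma$, in both cases every radial multiplier of $L^p(\R^d)$ is a spectral multiplier of $L^p(G)$. The next two theorems show that the converse is false. They hold on all M\'etivier groups. We write $B^s_{r,\infty}$ for the usual Besov space on $\R$.

\begin{theorem}\label{thm:MH}
Let $1<p<\infty$ and $2\le r\le\infty$ satisfy $1/r<(d_1+1)\gamma/2$. Then
\[
\|F(\sqrt L)\|_{p\to p}\lesssim\sup_{s>0}\|\eta F(s\,\cdot\,)\|_{B^{d\gamma}_{r,\infty}}.
\]
\end{theorem}

We may take $r=\infty$ for every $p\ne2$, and $r=2$ for $1<p<2(d_1+1)/(d_1+3)$. In the latter range, the $L^2$-Sobolev condition of order $s$ therefore suffices exactly when $s\ge d\gamma$. This range contains those of \cite{Ni24} and \cite{MNSS}.

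\begin{theorem}\label{thm:BR}
Let $1<p\le2(d_1+1)/(d_1+3)$ and $\delta\ge0$. The Bochner--Riesz means $(1-sL)_+^\delta$, $s>0$, are uniformly bounded on $L^p(G)$ if and only if
\[
\delta\ge d\Big(\frac1p-\frac12\Big)-\frac12 .
\]
\end{theorem}

The new feature is boundedness in the case of equality. The necessity is due to Martini, as quoted in \cite{MNSS}, and also follows from Proposition \ref{prop:nec} below.

Along the way we prove, for $d_1\ge4$, $p_*'<q<\infty$, $\lambda\ge1$ and $\psi\in C_c^\infty(1/4,4)$, the lossless local smoothing estimate
\begin{equation}\label{eq:LS-intro}
\big\|e^{it\sqrt L}\psi(\sqrt L/\lambda)f\big\|_{L^q([1,2]\times G)}\lesssim\lambda^{d(\frac12-\frac1q)-\frac12}\|f\|_q .
\end{equation}
An estimate of this kind is conjectured for Heisenberg groups in \cite{MNSS}.

We do not claim that $p_*$ is optimal, and we do not treat $p=1$. For $d_2=1$, Theorem \ref{thm:char} leaves a gap in the second index of \eqref{eq:norm}.

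\subsection{Structure of the paper}

Section \ref{sec:sketch} outlines the argument. Section \ref{sec:prelim} collects facts on twisted Laplacians, and Section \ref{sec:kernel} locates the mass of the wave kernel. In Section \ref{sec:single} we estimate the dyadic pieces of a multiplier, and in Section \ref{sec:sum} we sum them. Section \ref{sec:nec} contains the necessary condition and the proof of Theorem \ref{thm:BR}.

\subsection{Notation}

We let $\N=\{0,1,\dots\}$ and $\hat F(t)=\int F(\lambda)e^{-it\lambda}\,d\lambda$. Points of $G$ are written $z=(x,u)$, with product $(x+x',u+u'+\frac12[x,x'])$. The Carnot--Carath\'eodory distance from $z$ to the identity is $|z|_G\sim|x|+|u|^{1/2}$. The kernel of a left-invariant operator $P$ is the distribution $k$ with $Pf=f*k$. The exponent $N$ is arbitrarily large, and $\eps>0$ may decrease from line to line. Implicit constants never depend on $F$ or on the scales $T$, $M$, $R$ introduced below.

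Since $L$ is real and self-adjoint, $F(\sqrt L)$ has the same norm on $L^p$ and $L^{p'}$. From now on $1<p<2$ and $q=p'$, so that $\gamma=1/2-1/q$.

\section{Sketch of the proof}\label{sec:sketch}

Suppose that $F$ is supported in $[1/2,2]$. Decompose it into pieces $F_j$ whose Fourier transforms live where $|t|\sim T=2^j$. Under our hypotheses, the operators $F_j(\sqrt L)$ are only uniformly bounded on $L^p$. In $\R^d$, all of them are extremized by the same bump function, and their sum is unbounded.

On $G$ we decompose further, as in \cite{Ni23,Ni24}, according to the size $1/M$ of the central frequency $\mu$. The main contribution to $F_j(\sqrt L)$ comes from $M\sim T$, so different values of $j$ act on essentially disjoint central frequencies. Moreover, a piece can only be extremal on functions concentrated on isolated cells of dimensions $1\times M$. We express this by a gain in norms that involve local $L^2$-averages. Littlewood--Paley theory in the center, combined with a Carleson measure inequality, then sums the pieces without loss. The second of these tools is used in the spirit of \cite{HNS,LRS,PRS}.

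For Theorems \ref{thm:MH} and \ref{thm:BR}, the estimates for the pieces come from the spectral cluster bounds of \cite{Ni23} and a localization of the kernel to a box of dimensions $M\times TM$. For Theorem \ref{thm:char}, we adapt the density decomposition of \cite{HNS}; see also \cite{LS}. This requires a lossless description of the wave kernel after many conjugate points. We obtain it from the subordination method of M\"uller and Seeger \cite{MuSe} and the exact evolution of Gaussians. The use of a complex phase to pass the caustics, followed by a decomposition as in \cite{SSS}, is due in this setting to Martini and M\"uller \cite{MM}, who proved fixed-time bounds with an arbitrarily small loss.

\section{Sub-Laplacians on M\'etivier groups}\label{sec:prelim}

\subsection{Twisted Laplacians}

Let $\mathbf U=(-iU_1,\dots,-iU_{d_2})$ and $U=|\mathbf U|$. If $f^\mu(x)=\int f(x,u)e^{-i\langle\mu,u\rangle}\,du$, then
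\[
(H(L,\mathbf U)f)^\mu=H(L^\mu,\mu)f^\mu,\qquad L^\mu=-\Delta_x+\tfrac14|J_\mu x|^2-i\langle J_\mu x,\nabla_x\rangle;
\]
see \cite[Section 3]{Ni23}. Put $B_\mu=(-J_\mu^2)^{1/2}$. Because $G$ is a M\'etivier group, $B_\mu$ is smooth for $\mu\ne0$ and its eigenvalues are comparable to $|\mu|$. Also $L^\mu\ge\frac12\tr B_\mu\gtrsim|\mu|$. Mehler's formula (see \cite[Section 4.1]{Ni23}) reads
\begin{equation}\label{eq:Mehler}
e^{-\sigma L^\mu}\delta_0(x)=(4\pi\sigma)^{-d_1/2}\det\Big(\frac{\sigma B_\mu}{\sinh\sigma B_\mu}\Big)^{1/2}e^{-\frac14\langle B_\mu\coth(\sigma B_\mu)x,x\rangle}.
\end{equation}
It holds for $\Re\sigma>0$, and by continuity for imaginary $\sigma\neq0$ with $\|\sigma B_\mu\|<\pi$.

Let $m^\mu$ be the positive measure with $\int H\,dm^\mu=H(L^\mu)\delta_0(0)$. By \eqref{eq:Mehler}, $m^\mu([0,\lambda])\lesssim\lambda^{d_1/2}$. Hence, uniformly in $\mu$,
\begin{equation}\label{eq:delta}
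\|H(L^\mu)\delta_0\|_2+\|H(L^\mu)\delta_0\|_\infty\lesssim\sup_{\lambda\ge0}\,(1+\lambda)^{d_1}|H(\lambda)|.
\end{equation}

We need the following spectral cluster estimate. It is Theorem 4.1 of \cite{Ni23} after an orthogonal change of variables.

\begin{theorem}\label{thm:cluster}
Let $1<p\le2(d_1+1)/(d_1+3)$. Uniformly for $n\in\N$ and $\mu$ in a bounded set,
\[
\|\mathbf 1_{[n,n+1)}(L^\mu)\|_{p\to2}\lesssim(n+1)^{\frac{d_1}2(\frac1p-\frac12)-\frac12}.
\]
\end{theorem}

In the next lemma, $\mu\ne0$, $B=B_\mu$, $J=J_\mu$, and the inner product is extended bilinearly.

\begin{lemma}\label{lem:gauss}
For $\xi\in\R^{d_1}$, let $g_\xi(x)=e^{i\langle\xi,x\rangle-\frac14\langle Bx,x\rangle}$. For $\Re\sigma\ge0$, the function $e^{-\sigma L^\mu}g_\xi(x)$ equals
\begin{equation}\label{eq:gauss}
e^{-\frac\sigma2\tr B}\exp\Big(-\tfrac14\langle Bx,x\rangle+i\langle e^{-\sigma(B+iJ)}\xi,x\rangle-\tfrac12\langle B^{-1}(1-e^{-2\sigma B})\xi,\xi\rangle\Big).
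\end{equation}
For $\sigma=is$ with $s$ real, the real part of the last exponent is
\begin{equation}\label{eq:gauss-imag}
-\tfrac14\big|B^{1/2}\big(x-2B^{-1}\sin(sB)e^{sJ}\xi\big)\big|^2 .
\end{equation}
For $\sigma>0$,
\begin{equation}\label{eq:gauss-real}
\|e^{-\sigma L^\mu}g_\xi\|_2\lesssim|\mu|^{-d_1/4}\exp\big(-\tfrac14\langle B^{-1}(1-e^{-4\sigma B})\xi,\xi\rangle\big).
\end{equation}
\end{lemma}

\begin{proof}
The matrices $B$ and $J$ commute, and $\langle Jx,Bx\rangle=0$. Hence, for complex $\xi$,
\[
L^\mu g_\xi=\big(\tfrac12\tr B+\langle\xi,\xi\rangle+i\langle(B+iJ)\xi,x\rangle\big)g_\xi .
\]
For $\xi_\sigma=e^{-\sigma(B+iJ)}\xi$ we have $\langle\xi_\sigma,\xi_\sigma\rangle=\langle e^{-2\sigma B}\xi,\xi\rangle$. So \eqref{eq:gauss} is a Schwartz solution of $\partial_\sigma h=-L^\mu h$ with initial value $g_\xi$. If $\sigma=is$, then $\Im\xi_\sigma=-\sin(sB)e^{sJ}\xi$. If $\sigma>0$, then $\Im\xi_\sigma=-\frac12JB^{-1}(1-e^{-2\sigma B})\xi$. Completing the square in $x$ gives \eqref{eq:gauss-imag} and \eqref{eq:gauss-real}.
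\end{proof}

\subsection{Truncated wave kernels}

Fix an even $\chi_0\in C_c^\infty(-2,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$, and let $\chi=\chi_0-\chi_0(2\,\cdot\,)$. Fix a real $\psi\in C_c^\infty(1/4,4)$ with $\psi=1$ on $[1/2,2]$. The last property is only used in Sections \ref{sec:sum} and \ref{sec:nec}.

The function $B_\theta\cot B_\theta=1+\frac13J_\theta^2+\cdots$ is analytic near $\theta=0$, and $|J_\theta y|\sim|\theta||y|$. We may therefore fix a large power of two $C_0$ such that, for $|\theta|\le20/C_0$,
\begin{equation}\label{eq:concave}
\|B_\theta\|\le1\quad\text{and}\quad\nabla_\theta^2\langle B_\theta\cot(B_\theta)y,y\rangle\le-c|y|^2 .
\end{equation}

Throughout, $T=2^j\ge1$ and $M\le C_0T$ are powers of two, and
\[
K=\frac{C_0T}M,\qquad S=T^{d-1}K^{d_2-d_1},\qquad
\chi_M=\begin{cases}\chi(M\,\cdot\,)&\text{if }K>1,\\ \chi_0(M\,\cdot\,)&\text{if }K=1.\end{cases}
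\]
For fixed $T$, we have $\sum_M\chi_M=1$ on $(0,\infty)$. Let $W_t$ be the kernel of
\[
e^{-it\sqrt L}\psi(\sqrt L)\chi_M(U).
\]
Note that $W_{-t}=\overline{W_t}$. The kernel vanishes unless $M\gtrsim1$, which we assume. In particular, $K\lesssim T$ and $S\gtrsim1$. We call a function \emph{negligible} on a set if its restriction to that set has norm $O(T^{-N})$ in $L^1\cap L^2$.

Let $|z|_M$ be the distance from $z$ to the identity in the left-invariant Riemannian metric for which the $X_i$ and $MU_l$ are orthonormal. Write $D_R=\{|z|_M\le R\}$. Then
\[
|z|_M\le\min\{|z|_G,\,|x|+|u|/M\},\qquad D_R\subseteq\{|x|\le R,\ |u|\le RM+CR^2\}.
\]
Thus $|D_R|\lesssim R^QM^{d_2}$ for $R\ge1$, and $|D_R|\lesssim R^dM^{d_2}$ for $R\lesssim M$.

We use the following subordination formula from \cite{MuSe}. For $t\ge1$ and $\lambda\ge0$,
\begin{equation}\label{eq:subord}
e^{-it\sqrt\lambda}\psi(\sqrt\lambda)=t^{-1/2}\int\alpha_t(s/t)\,e^{-it^2/(4s)}e^{-is\lambda}\,ds+e_t(\lambda).
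\end{equation}
Here $\alpha_t$ is bounded in $C_c^\infty([1/10,3])$ and $|e_t(\lambda)|\lesssim t^{-N}(1+\lambda)^{-N}$. Indeed, the inverse Fourier transform of the left-hand side is $\pi^{-1}\int e^{is\kappa^2-it\kappa}\kappa\psi(\kappa)\,d\kappa$, and \eqref{eq:subord} follows by stationary phase.

\begin{lemma}\label{lem:basic}
There is $c_0\in(0,1/2)$ such that the following bounds hold.
\begin{enumerate}
\item[(i)] For $m\in C_c^\infty(\R\times\R^{d_2})$, the kernel of $m(L,M\mathbf U)$ is bounded by a constant times $M^{-d_2}(1+|x|+|u|/M)^{-N}$.
\item[(ii)] $|W_t(z)|\lesssim M^{-d_2}(1+|z|_M)^{-N}$ if $|z|_M>2|t|$.
\item[(iii)] $|W_t(z)|\lesssim M^{-d_2}(1+|t|)^{-(d_1-1)/2}$ if $|t|\le c_0M$.
\end{enumerate}
Parts (ii) and (iii) remain true when $\psi$ and $\chi_M$ are replaced by their squares.
\end{lemma}

\begin{proof}
(i) Write $m(\lambda,\nu)=\int m_{u'}(\lambda)e^{i\langle u',\nu\rangle}\,du'$. By Hulanicki's theorem \cite{Hu}, the kernel $k_{u'}$ of $m_{u'}(L)$ is a Schwartz function whose seminorms decay rapidly in $u'$. The kernel in question is $\int k_{u'}(x,u+Mu')\,du'$.

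(ii) The operators $\cos(t\sqrt L)$ and $L^{-1/2}\sin(t\sqrt L)$ have $L^2$-norm at most $1+|t|$. Their kernels are supported in $\{|z|_G\le|t|\}$ by finite propagation speed \cite{Me}. Hence $W_t$ is a sum of two terms $\Phi_1*k_t*\Phi_2$, where $k_t$ is one of these kernels and $\Phi_1,\Phi_2$ are as in (i). Split $\Phi_1$ and $\Phi_2$ along the boundary of $D_{|z|_M/4}$. The term with both inner parts vanishes at $z$. The Cauchy--Schwarz inequality bounds the other terms.

(iii) For $|t|\le1$, use \eqref{eq:delta}. For $1\le t\le c_0M$, use \eqref{eq:subord}. If $c_0$ is small, then $\|sB_\mu\|\le1$ there, and \eqref{eq:Mehler} gives $|e^{-isL^\mu}\delta_0|\lesssim t^{-d_1/2}$. The term $e_t$ is covered by \eqref{eq:delta}. Now integrate over $s\sim t$ and $|\mu|\le2/M$.
\end{proof}

\section{Kernel estimates}\label{sec:kernel}

In this section $T$ is large and $t\in[T/2,2T]$. We use the coordinates
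\[
x=My,\qquad u=TMw,\qquad\text{so that}\quad dz=M^dT^{d_2}\,dy\,dw .
\]

\subsection{An oscillatory integral representation}

Fix $\kappa>0$, and let $1\le\Lambda\lesssim T$ satisfy $M\Lambda^2\gtrsim T^\kappa$. We shall take either $\Lambda=K^\kappa$ with $\kappa$ small, or $\Lambda=1$ when $M\ge T^{1/2}$.

\begin{lemma}\label{lem:param}
We have
\begin{equation}\label{eq:param}
W_t(z)=T^{1/2-d_2}M^{(n-d)/2}\int_{\R^n}\int_0^\infty e^{i\lambda M\Psi}a_t(\omega,\lambda)\,d\lambda\,d\omega+E_t(z),
\end{equation}
where $\|E_t\|_2\lesssim T^{-N}$ and
\[
\Psi=\langle\theta,w\rangle+\phi(y,\omega)-\frac{t^2}{4TM}.
\]
The amplitude $a_t$ has bounded derivatives of all orders. It is supported where $\lambda\sim1$ and $\omega$ is as follows.
\begin{enumerate}
\item If $K=1$, then $n=d_2$, $\omega=\theta$, $|\theta|\le12/C_0$, and $\phi=\frac{C_0}4\langle B_\theta\cot(B_\theta)y,y\rangle$. In this case also $\|E_t\|_\infty\lesssim T^{-N}$.
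\item If $K>1$, then $n=d$, $\omega=(\zeta,\theta)$, $|\zeta|\lesssim\Lambda$, and $|\theta|\sim K$. The phase $\phi$ is a quadratic form in $(y,\zeta)$ whose coefficients are bounded together with all their $\theta$-derivatives. Moreover, $\Im\phi\sim|y-Y_\theta\zeta|^2$ for uniformly bounded real matrices $Y_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from
\[
W_t(x,u)=(2\pi)^{-d_2}\int e^{i\langle\mu,u\rangle}\chi_M(|\mu|)\,e^{-it\sqrt{L^\mu}}\psi(\sqrt{L^\mu})\delta_0(x)\,d\mu .
\]
If $K=1$, insert \eqref{eq:subord} and \eqref{eq:Mehler}, and substitute $s=T/\lambda$ and $\mu=\lambda\theta/T$. This gives (1), the contribution of $e_t$ being controlled by \eqref{eq:delta}.

Let $K>1$, so that $|\mu|\sim1/M$. As tempered distributions, $\delta_0=(2\pi)^{-d_1}\int g_\xi\,d\xi$. By \eqref{eq:gauss-real} with $\sigma=M$,
\[
\|\psi(\sqrt{L^\mu})g_\xi\|_2\lesssim e^{16M}\|e^{-ML^\mu}g_\xi\|_2\lesssim M^{d_1/4}e^{16M-cM|\xi|^2}.
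\]
For $C_1$ large, we may therefore replace $\delta_0$ by $(2\pi)^{-d_1}\int\chi_0(|\xi|/(C_1\Lambda))g_\xi\,d\xi$ at the cost of an $L^2$-error $O(T^Ce^{-cM\Lambda^2})=O(T^{-N})$. The new function has $L^2$-norm $O(T^C)$, so the term $e_t$ in \eqref{eq:subord} again contributes $O(T^{-N})$.

In the main term use \eqref{eq:gauss}, and substitute $s=T/\lambda$, $\mu=\lambda\theta/T$, $\xi=\lambda\zeta$. With $b_\theta=(M/T)B_\theta$, we obtain \eqref{eq:param}, where
\[
i\phi=-\tfrac14\langle b_\theta y,y\rangle+i\langle e^{-iB_\theta}e^{J_\theta}\zeta,y\rangle-\tfrac12\langle b_\theta^{-1}(1-e^{-2iB_\theta})\zeta,\zeta\rangle,
\]
and where the factor $e^{-\frac i2\tr B_\theta}$ is part of the amplitude. For $|\theta|\sim K$, the eigenvalues of $b_\theta$ are comparable to $1$, and all derivatives of $B_\theta$ and $J_\theta$ of positive order are bounded. As $iB_\theta$ and $J_\theta$ are skew-adjoint, Duhamel's formula shows that their exponentials have bounded derivatives. Finally, \eqref{eq:gauss-imag} gives the claim on $\Im\phi$, with $Y_\theta=2b_\theta^{-1}\sin(B_\theta)e^{J_\theta}$.
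\end{proof}

\begin{lemma}\label{lem:box}
If $C$ is a large constant, then $W_t$ is negligible outside
\[
\cQ_\Lambda=\{|x|\le C\Lambda M,\ |u|\le C^3\Lambda^2TM\}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(ii), $W_t$ is negligible outside $D_{5T}$. This settles the case $K=1$. Let $K>1$. Since $|D_{5T}|\lesssim T^Q$, it suffices to show that the integral in \eqref{eq:param} is $O(T^{-N})$ at every point outside $\cQ_\Lambda$. If $|y|>C\Lambda$, then $\Im\Psi\gtrsim\Lambda^2$, and this is clear. If $|y|\le C\Lambda$, all $\theta$-derivatives of $\phi$ are $O(C^2\Lambda^2)$. For $|w|>C^3\Lambda^2$ we then have $|\nabla_\theta\Psi|\sim|w|$, and each integration by parts in $\theta$ gains a factor $(M|w|)^{-1}\lesssim T^{-\kappa}$.
\end{proof}

\subsection{Concentration near the wave front}

\begin{lemma}\label{lem:nonstat}
Let $M\ge1$. Suppose that $a(\omega,\lambda)$ has compact support, on which $\lambda\sim1$, and that $|\partial_\omega^\alpha\partial_\lambda^ka|\lesssim M^{|\alpha|/2}$. Let $\Psi(\omega)$ be smooth on the $c$-neighborhood of the $\omega$-support of $a$, with $\Im\Psi\ge0$ and with bounded derivatives of all orders $\ge2$. Put $h=|\Psi|+|\nabla\Psi|^2$. Then
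\[
\Big|\iint e^{i\lambda M\Psi}a\,d\lambda\,d\omega\Big|\lesssim\int(1+Mh(\omega))^{-N}\,d\omega,
\]
where the last integral is taken over the $\frac c2M^{-1/2}$-neighborhood of that support.
\end{lemma}

\begin{proof}
For nearby points, Taylor's formula gives
\begin{equation}\label{eq:Taylor}
h(\omega')\lesssim h(\omega)+|\omega-\omega'|^2 .
\end{equation}
Use a partition of unity on cubes whose side is a small multiple of $M^{-1/2}$. On each cube, $1+Mh$ and $A=1+M|\Psi|+M^{1/2}|\nabla\Psi|$ vary by bounded factors. Rescale the cube to unit size, and regard $f=\lambda M\Psi$ as a function of $\lambda$ and the rescaled variable. All its derivatives of positive order are $O(A)$, and $1+|\nabla f|\gtrsim A$. If $A$ is large, integration by parts along $\overline{\nabla f}/|\nabla f|^2$ gains $A^{-2N}$, because $|e^{if}|\le1$. Finally, $A^2\ge1+Mh$.
\end{proof}

\begin{proposition}\label{prop:front}
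Suppose that $M\ge T^{1/2}$. Then $\|W_t\|_1\lesssim S^{1/2}$. Given $t_0\in[T/2,2T]$ and $1\le R\le2M$, there is a set $\Omega\subseteq G$ with $|\Omega|\lesssim RSM^{d_2}$ such that
\begin{equation}\label{eq:front}
\int_{G\setminus\Omega}|W_t(z_0^{-1}z)|\,dz\lesssim R^{-N}S^{1/2}\quad\text{whenever }|t-t_0|\le R\text{ and }z_0\in D_R .
\end{equation}
If $K=1$, we also have
\begin{equation}\label{eq:low}
\|\chi_0(RMU)W_t\|_1\lesssim R^{-1/2}S^{1/2}\quad\text{for }1\le R\le T.
\end{equation}
\end{proposition}

\begin{proof}
We take $\Lambda=1$. Let $\cO\subseteq\cO'$ be neighborhoods, of widths $c$ and $2c$, of the set of $\omega$ in Lemma \ref{lem:param}, where $c$ is small. Let $\cQ'$ be a box with dimensions comparable to those of $\cQ_1$ that contains $D_{2M}\cQ_1\cQ_1$. On $\cQ'$, the variables $y$ and $w$ are bounded, and $E_t$ is negligible. Put $h_t(z,\omega)=|\Psi|+|\nabla_\omega\Psi|^2$.

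\medskip
(1) \textit{A sublevel set estimate.} Let $V(\delta)$ be the measure of the set of $(y,w,\omega)$ with $z\in\cQ'$, $\omega\in\cO'$ and $h_t\le\delta$. We claim that
\begin{equation}\label{eq:sublevel}
V(\delta)\lesssim K^{d_2-1}\delta^{n/2+1}\quad\text{for all }\delta>0.
\end{equation}
Fix $\theta$, and let $Z$ be the corresponding section of this set. It consists of points $(y,w,\zeta)$, where $\zeta$ is absent if $K=1$. On $Z$, the variables $y$ and $\zeta$ are bounded, and
\[
|w+\Re\nabla_\theta\phi|\lesssim\delta^{1/2},\qquad|y-Y_\theta\zeta|\lesssim\delta^{1/2}\quad(\text{the latter if }K>1).
\]
Let $Z_s$ be the image of $Z$ under $(y,w,\zeta)\mapsto(sy,s^2w,s\zeta)$, for $1\le s\le2$. As $\phi$ is a quadratic form, the same conditions hold on $Z_s$. So all the $Z_s$ lie in a single set of measure $O(\delta^{n/2})$. On $Z_s$ we also have
\[
|\langle\theta,w\rangle+\Re\phi-s^2\tau|\le4\delta,\qquad\text{where }\tau=t^2/(4TM)\sim K.
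\]
Hence a given point belongs to $Z_s$ only for $s$ in a set of measure $O(\delta/K)$. It follows that $|Z|\le\int_1^2|Z_s|\,ds\lesssim\delta^{n/2+1}/K$. Integration in $\theta$ gives \eqref{eq:sublevel}.

\medskip
(2) \textit{The mass of the kernel.} Observe that
\[
T^{1/2-d_2}M^{(n-d)/2}\cdot M^dT^{d_2}\cdot K^{d_2-1}M^{-n/2-1}\sim S^{1/2}.
\]
Apply Lemma \ref{lem:nonstat} to \eqref{eq:param}, split the integral according to the dyadic size of $Mh_t$, and use \eqref{eq:sublevel}. Together with Lemma \ref{lem:box}, this gives $\|W_t\|_1\lesssim S^{1/2}$ and
\begin{equation}\label{eq:tail}
\int_{G\setminus\Omega_t}|W_t|\lesssim R^{-N}S^{1/2},\qquad\Omega_t=\Big\{z\in\cQ_1:\inf_{\omega\in\cO}h_t(z,\omega)\le R/M\Big\}.
\end{equation}

\medskip
(3) \textit{Translations.} Put $\delta=R/M\le2$. Left translation by $z_0\in D_R$ moves a point of $\cQ_1$ by $O(R)$ in $x$ and by $O(RM)$ in $u$. It thus changes $y$ by $O(\delta)$ and $w$ by $O(\delta/K)$. Replacing $t$ by $t_0$ changes $\tau$ by $O(\delta)$. Since $|\theta|\lesssim K$, both $\Psi$ and $\nabla_\omega\Psi$ change by $O(\delta)$. Consequently,
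\[
z_0\Omega_t\subseteq\Omega:=\Big\{z\in\cQ':\inf_{\omega\in\cO}h_{t_0}(z,\omega)\le C\delta\Big\},
\]
and \eqref{eq:front} follows from \eqref{eq:tail}. If $z\in\Omega$, then by \eqref{eq:Taylor} we have $h_{t_0}(z,\cdot\,)\lesssim\delta$ on a ball in $\cO'$ of radius comparable to $\delta^{1/2}$. Therefore
\[
|\Omega|\lesssim M^dT^{d_2}\,\delta^{-n/2}V(C'\delta)\lesssim M^dT^{d_2}K^{d_2-1}R/M\sim RSM^{d_2}.
\]

\medskip
(4) \textit{Low central frequencies.} Let $K=1$. We have $\chi_0(RMU)=\chi_0(RMU)\chi_0(\frac12R^{1/2}MU)$, and the first factor is bounded on $L^1$. It thus suffices to estimate $\chi_0(\frac12R^{1/2}MU)W_t$. This is the convolution of $W_t$ in $u$ with a Schwartz function at scale $O(T^{3/2})$, so it is negligible outside $\cQ'$. It is given by \eqref{eq:param} with the extra factor $\chi_0(\frac12C_0R^{1/2}\lambda|\theta|)$ in the amplitude. Lemma \ref{lem:nonstat} still applies because $R\le T$. Now $\theta$ ranges over a ball of radius $O(R^{-1/2})$, so steps (1) and (2) gain a factor $R^{-d_2/2}$.
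\end{proof}

\section{Single scale estimates}\label{sec:single}

For $R,\rho>0$, let $\cA_Rg(z)$ be the mean of $g(zz')$ over $|z'|_G\le R$, and let $\cZ_\rho g(x,u)$ be the mean of $g(x,u+u')$ over $|u'|\le\rho$. Let $\cA_0$ and $\cZ_0$ be the identity. Put
\[
\|g\|_{R,\rho}=\big\|(\cA_R\cZ_\rho|g|^2)^{1/2}\big\|_q .
\]
This is the norm in $L^q(G;\mathcal H)$ of the family of right translates of $g$, where $\mathcal H$ is an $L^2$-space that does not depend on $q$. Complex interpolation in $q$ is therefore available. The operators $\cA_R$ and $\cZ_\rho$ commute and are contractions on $L^{q/2}$. If $R'\lesssim R$, then $\cA_R\lesssim\cA_{CR}\cA_{R'}$ on non-negative functions, and similarly for $\cZ$. Hence
\begin{equation}\label{eq:mono}
\|g\|_{R,\rho}\lesssim\|g\|_{R',\rho'}\quad\text{if }0\le R'\lesssim R\text{ and }0\le\rho'\lesssim\rho .
\end{equation}

For a function $F$ on $\R$, define $F_j$ by $\hat F_0=\chi_0\hat F$ and $\hat F_j=\chi(2^{-j}\,\cdot\,)\hat F$ for $j\ge1$. With $T=2^j$, let
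\[
P_Mf=F_j(\sqrt L)\psi(\sqrt L)\chi_M(U)f=\frac1{2\pi}\int_{I_j}\hat F_j(t)\,f*W_{-t}\,dt .
\]
We are going to prove estimates of the following form, for all $M$ and all $1\le R\le T$:
\begin{align}
\|P_Mf\|_q&\le a_jK^{-\eps}\|f\|_q,\tag{A}\label{A}\\
\|P_Mf\|_{R,0}&\le a_jK^CR^{-\eps}\|f\|_q,\tag{B}\label{B}\\
\|P_Mf\|_{0,RT}&\le a_jK^CR^{-\eps}\|f\|_q,\tag{C}\label{C}\\
\|\chi_0(RMU)P_Mf\|_q&\le a_jR^{-\eps}\|f\|_q\qquad\text{if }K=1.\tag{D}\label{D}
\end{align}
For bounded $T$, all estimates of this section follow from Lemma \ref{lem:basic}(i), so we assume that $T$ is large.

\subsection{Estimates via spectral clusters}

\begin{lemma}\label{lem:loc}
Let $\cQ=\{|x|\le\alpha,\ |u|\le\beta\}$ with $1\lesssim\alpha^2\lesssim\beta$, and let $0\le R\le\alpha$ and $0\le\rho\le\beta$. If $Pf=f*k$ satisfies $\|Pf\|_{R,\rho}\le A\|f\|_2$, then
\[
\|Pf\|_{R,\rho}\lesssim|\cQ|^\gamma\big(A+\|k\|_{L^1\cap L^2(G\setminus\cQ)}\big)\|f\|_q .
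\]
\end{lemma}

\begin{proof}
By Young's inequality, convolution with $k\mathbf 1_{G\setminus\cQ}$ maps both $L^2$ and $L^q$ to $L^q$, with norm at most $\|k\|_{L^1\cap L^2(G\setminus\cQ)}$. We may thus assume that $k$ is supported in $\cQ$.

The product sets satisfy $|\cQ^n|\lesssim_n|\cQ|$. Choose a maximal family of disjoint translates $z_i\cQ$. The sets $z_i\cQ^2$ cover $G$, and for fixed $n$ the sets $z_i\cQ^n$ have bounded overlap. Write $f=\sum f_i$, where the $f_i$ are restrictions of $f$ to disjoint subsets of the $z_i\cQ^2$. Then
\[
\|Pf\|_{R,\rho}^q\lesssim\sum_i\|Pf_i\|_{R,\rho}^q\le A^q\sum_i\|f_i\|_2^q\lesssim A^q|\cQ|^{q\gamma}\|f\|_q^q.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:ST}
Let $r\ge2$ and $\frac1{d_1+1}<\frac{r\gamma}2<\frac12$. Then \eqref{A}, \eqref{B} and \eqref{C} hold with
\[
a_j=CT^{d\gamma}\sup_{|j'-j|\le1}\|F_{j'}\|_r .
\]
If $r=2$ and $\gamma=\frac1{d_1+1}$, then \eqref{A} and \eqref{C} still hold.
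\end{proposition}

\begin{proof}
First let $r=2$. Put $q_0=2(d_1+1)/(d_1-1)$, so that $q\ge q_0$, and let $q_0\le q_1\le q$. For $|\mu|\le2/M$, the operator $L^\mu$ is conjugate to $M^{-1}L^{M\mu}$ by a dilation. So Theorem \ref{thm:cluster} gives
\[
\|\mathbf 1_{[n/M,(n+1)/M)}(L^\mu)\|_{q_1'\to2}\lesssim M^{-1/2}\quad\text{if }n+1\sim M.
\]
Since $\hat F_j$ is supported in $[-2T,2T]$, the Plancherel--P\'olya inequality yields
\[
\sum_{n\in\Z}\ \sup_{[n/T,(n+1)/T]}|F_j|^2\lesssim T\|F_j\|_2^2 .
\]
As $M\lesssim T$, orthogonality of the clusters and duality now show that $(F_j\psi)(\sqrt{L^\mu})$ maps $L^2$ to $L^{q_1}$ with norm $O(K^{1/2}\|F_j\|_2)$. By Plancherel's theorem in $u$ and Minkowski's inequality,
\begin{equation}\label{eq:mixed}
\|P_Mf\|_{L^{q_1}_xL^2_u}\lesssim K^{1/2}\|F_j\|_2\|f\|_2 .
\end{equation}
For $g=P_Mf$, we have
\begin{align}
\|g\|_q&\lesssim M^{-d_2\gamma}\|g\|_{L^q_xL^2_u},\label{eq:B1}\\
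\|g\|_{R,0}&\lesssim R^{-d_1(1/q_0-1/q)}M^{-d_2\gamma}\|g\|_{L^{q_0}_xL^2_u},\label{eq:B2}\\
\|g\|_{0,RT}&\lesssim(RT)^{-d_2\gamma}\|g\|_{L^q_xL^2_u}.\label{eq:B3}
\end{align}
Here \eqref{eq:B1} is Bernstein's inequality in $u$, and \eqref{eq:B3} is Young's inequality in $u$ for $|g|^2$. For \eqref{eq:B2}, Minkowski's inequality bounds $\|\cA_R|g|^2(x,\cdot\,)\|_{q/2}$ by a constant times the mean of $\|g(x+x',\cdot\,)\|_q^2$ over $|x'|\le R$. Then apply Young's inequality in $x$ and Bernstein's inequality in $u$.

By Lemma \ref{lem:box} with $\Lambda=K^\kappa$, the kernel of $P_M$ has norm $O(T^{-N}\|F_j\|_2)$ in $L^1\cap L^2$ outside a box of measure $O(K^{Q\kappa}M^dT^{d_2})$. So \eqref{eq:mixed}, \eqref{eq:B1} and Lemma \ref{lem:loc} give
\[
\|P_M\|_{q\to q}\lesssim K^{Q\kappa+1/2}(M^{d_1}T^{d_2})^\gamma\|F_j\|_2\sim K^{Q\kappa+1/2-d_1\gamma}\,T^{d\gamma}\|F_j\|_2 .
\]
Since $d_1\gamma\ge d_1/(d_1+1)>1/2$, this is \eqref{A} if $\kappa$ is small.

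For \eqref{B} and \eqref{C}, apply Lemma \ref{lem:loc} with the box $\{|x|\le CT,\ |u|\le CT^2\}$, which contains $D_{5T}$ and has measure $O(T^Q)$. Note that $T^{Q\gamma}M^{-d_2\gamma}\lesssim K^{d_2\gamma}T^{d\gamma}$. Thus \eqref{eq:B3} gives \eqref{C}, and \eqref{eq:B2} gives \eqref{B} when $q>q_0$.

Now let $r>2$. We interpolate the bilinear map $(F,f)\mapsto P_Mf$ between the case just proved, with $\gamma$ replaced by $r\gamma/2$, and the bound $\|P_Mf\|_2\lesssim\|F\|_\infty\|f\|_2$. This gives the three estimates with $a_j=CT^{d\gamma}\|F\|_r$. Finally, $F_j$ does not change if we replace $F$ by $F_{j-1}+F_j+F_{j+1}$.
\end{proof}

\subsection{Estimates via a density decomposition}

In this subsection $d_1\ge4$ and $1<p<p_*$. The latter condition means that $\gamma<1/2$ and
\begin{equation}\label{eq:range}
(d_1-1)\gamma>1\quad\text{and}\quad(d_1-d_2)\gamma>1/q .
\end{equation}

\begin{lemma}\label{lem:LS}
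We have $\|f*W_t\|_{L^q(I_j\times G)}\lesssim K^{-\eps}T^{(d-1)\gamma}\|f\|_q$.
\end{lemma}

Summing over $M$ and rescaling, we obtain \eqref{eq:LS-intro}.

\begin{proof}
Suppose first that $M<T^{1/2}$. By Lemma \ref{lem:basic}(i), $\|f*W_t\|_q\lesssim M^{-d_2\gamma}\|f\|_2$. Lemmas \ref{lem:box} and \ref{lem:loc} then give $\|f*W_t\|_q\lesssim K^{Q\kappa-d_1\gamma}T^{d\gamma}\|f\|_q$. Integration in $t$ costs a factor $T^{1/q}=T^{1/2-\gamma}\le KT^{-\gamma}$. This suffices, because $d_1\gamma>1$.

Now let $M\ge T^{1/2}$. Split $[T/2,2T]$ into $O(K)$ intervals $I$ of length at most $c_0M$. We shall prove that
\begin{equation}\label{eq:W}
\|\cW f\|_p\lesssim S^\gamma\|f\|_{L^p(I\times G)},\qquad\cW f=\int_If(t,\cdot\,)*W_t\,dt,
\end{equation}
whenever $1/(d_1-1)<\gamma<1/2$. By duality and complex conjugation, the left-hand side in the lemma is then at most $CK^{1/q}S^\gamma\|f\|_q$, and we conclude by \eqref{eq:range}.

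For the rest of the proof, all norms on $G$ are taken with respect to $M^{-d_2}dz$, and all norms on $I\times G$ with respect to $d\nu=M^{-d_2}dt\,dz$. This does not affect \eqref{eq:W}. By Marcinkiewicz interpolation, it suffices to show that
\[
\|\cW f\|_p\lesssim S^\gamma\nu(E)^{1/p}\quad\text{if }|f|\le\mathbf 1_E .
\]
For points $\mathbf z=(t,z)$ and $\mathbf z'=(t',z')$, use the distance $D=\max\{|t-t'|,|z^{-1}z'|_M\}$, with closed balls $B(\mathbf z,R)$. Define the density
\[
\mathcal D(\mathbf z)=\max_R\ R^{-1}\nu(E\cap B(\mathbf z,R)),
\]
where $R$ runs over the powers of two in $[1,M]$. Let $E_1=\{\mathbf z\in E:\mathcal D<2\}$, and let $E_v=\{\mathbf z\in E:v\le\mathcal D<2v\}$ for $v=2,4,\dots$. Put $f_v=f\mathbf 1_{E_v}$ and $\sigma=(d_1-1)/2>1$.

\medskip
(1) \textit{The $L^2$-estimate.} We claim that every $g$ supported in $E_v$ satisfies
\begin{equation}\label{eq:L2}
\|\cW g\|_2\lesssim v^{1/(2\sigma)}\|g\|_2 .
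\end{equation}
The kernel of $\cW^*\cW$ with respect to $\nu$ is $M^{d_2}\tilde W_{t-t'}(z^{-1}z')$, where $\tilde W$ is formed with $\psi^2$ and $\chi_M^2$. By Lemma \ref{lem:basic}, it is $O((1+D)^{-\sigma})$ everywhere, and it is $O(D^{-N})$ for $D>M$.

Cut $I$ into intervals of length $R_0=v^{1/\sigma}$, and expand $\|\cW g\|_2^2$ accordingly. Pairs of equal or adjacent intervals contribute $O(R_0\|g\|_2^2)$, by the Cauchy--Schwarz inequality in $t$. For all other pairs, $D\ge R_0$. By Schur's test and the definition of $E_v$, they contribute at most $\|g\|_2^2$ times a constant multiple of
\[
\sum_{R_0\le R\le M}vR^{1-\sigma}+\sum_{R>M}R^{Q+1-N}\lesssim vR_0^{1-\sigma}=R_0,
\]
where the sums are dyadic. This proves \eqref{eq:L2}.

\medskip
(2) \textit{The $L^1$-estimate.} We claim that
\begin{equation}\label{eq:L1}
\|\cW f_v\|_1\lesssim S^{1/2}v^{-1/2+1/(2\sigma)}\nu(E).
\end{equation}
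For $v=1$, this follows from $\int|W_t|\,dz\lesssim S^{1/2}$. Let $v\ge2$. A Vitali selection, in order of decreasing radius, gives disjoint balls $B(\mathbf z_i,R_i)$ with $1\le R_i\le M$ and $\nu(E\cap B(\mathbf z_i,R_i))\ge vR_i$, such that the balls $B(\mathbf z_i,2R_i)$ cover $E_v$. In particular, $\sum_iR_i\le\nu(E)/v$. Since $\nu(B(\mathbf z_i,R_i))\lesssim R_i^{d+1}$, we also have $R_i\gtrsim v^{1/d}$.

Write $f_v=\sum_if_{v,i}$, where $f_{v,i}$ is the restriction of $f_v$ to a subset of $B(\mathbf z_i,2R_i)$ and these subsets are disjoint. Proposition \ref{prop:front}, left-invariance and the Cauchy--Schwarz inequality give
\[
\|\cW f_{v,i}\|_1\lesssim(R_iS)^{1/2}\|\cW f_{v,i}\|_2+R_i^{-N}S^{1/2}\|f_{v,i}\|_1 .
\]
Apply \eqref{eq:L2} to each $f_{v,i}$ and sum over $i$, using $\sum_iR_i^{1/2}\|f_{v,i}\|_2\le v^{-1/2}\nu(E)$. This proves \eqref{eq:L1}.

\medskip
By H\"older's inequality, \eqref{eq:L2} and \eqref{eq:L1} imply
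\[
\|\cW f_v\|_p\le\|\cW f_v\|_1^{2\gamma}\|\cW f_v\|_2^{1-2\gamma}\lesssim S^\gamma v^{-\gamma+1/(2\sigma)}\nu(E)^{1/p}.
\]
The sum over $v$ converges because $\gamma>1/(d_1-1)$.
\end{proof}

\begin{proposition}\label{prop:HNS}
The estimates \eqref{A}, \eqref{B} and \eqref{D} hold with
\[
a_j=CT^{(d-1)\gamma}\|\hat F\|_{L^p(I_j)}.
\]
If $d_2\ge2$, so does \eqref{C}.
\end{proposition}

\begin{proof}
By H\"older's inequality in $t$, it suffices to prove each estimate for $f*W_t$ in place of $P_Mf$, with an $L^q(I_j)$-norm in $t$ on the left and $a_j=CT^{(d-1)\gamma}$. Then \eqref{A} is Lemma \ref{lem:LS}.

By \eqref{eq:mono}, the other three estimates hold without the factor $R^{-\eps}$ for every $q>p_*'$. By interpolation, it is enough to prove them for $q=\infty$. For \eqref{D}, this is \eqref{eq:low}. For \eqref{B} and \eqref{C}, we may assume that $R\ge K$ and $M\ge T^{1/2}$, since otherwise they follow from \eqref{A}. Put $R_1=R/K\in[1,M]$. By \eqref{eq:mono}, we may replace the two norms by $\|\cdot\|_{R_1,0}$ and $\|\cdot\|_{0,R_1M}$.

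By duality and left-invariance, we have to bound $\|g*W_t\|_1$ for two kinds of $g$:
\begin{enumerate}
\item[(b)] $g$ is supported in $\{|z|_G\le R_1\}$, and $\|g\|_2\lesssim R_1^{-Q/2}$;
\item[(c)] $g=\delta_0\otimes g_0$, where $g_0$ is supported in $\{|u|\le R_1M\}$ and $\|g_0\|_2\lesssim(R_1M)^{-d_2/2}$.
\end{enumerate}
In both cases $g$ is a measure of mass $O(1)$ supported in $D_{R_1}$. So Proposition \ref{prop:front} gives
\[
\|g*W_t\|_1\lesssim(R_1SM^{d_2})^{1/2}\|g*W_t\|_2+R_1^{-N}S^{1/2}.
\]
In case (b), we have
\[
\|g*W_t\|_2\lesssim\|\chi_M(U)g\|_2\lesssim M^{-d_2/2}\|g\|_{L^2_xL^1_u}\lesssim M^{-d_2/2}R_1^{-d_1/2}.
\]
In case (c), Plancherel's theorem and \eqref{eq:delta} give $\|g*W_t\|_2\lesssim(R_1M)^{-d_2/2}$. Thus $\|g*W_t\|_1\lesssim R_1^{-1/2}T^{(d-1)/2}$ in case (b), and also in case (c) if $d_2\ge2$.
\end{proof}

\section{Summation over the scales}\label{sec:sum}

The following lemma is a form of the Carleson measure inequality of Coifman, Meyer and Stein \cite{CMS}. We use it on $G$, and also on $\R^{d_2}$, where $\cA$ is to be read as $\cZ$. The Hardy--Littlewood maximal operator, taken over all balls containing a point, is denoted by $\mathcal M$.

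\begin{lemma}\label{lem:Carleson}
Let $\varphi_k$ be the $L^1$-normalized dilate at scale $2^k$ of a fixed Schwartz function. Let $g_k$ be finitely many Hilbert space valued functions in $L^q$ with $g_k=g_k*\varphi_k$. Then
\[
\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_q\lesssim\|\mathcal C\|_q,\qquad\text{where }\mathcal C=\sup_{n\in\Z}\Big(\sum_{k\le n}\cA_{2^n}|g_k|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $w\ge0$ have norm $1$ in $L^{(q/2)'}$. Since $|g_k|^2\lesssim|g_k|^2*|\varphi_k|$, we have $\int|g_k|^2w\lesssim\int|g_k|^2w_k$, where $w_k=\sup_{n\ge k}\cA_{2^n}w$.

Fix $\lambda>0$, and consider the balls of radius $2^n$, $n\ge\min k$, on which $w$ has mean greater than $\lambda$. Their radii are bounded. Select disjoint balls $B_i$ among them, of radii $2^{n_i}$, in order of decreasing radius. Then $\{w_k>\lambda\}$ is covered by the doubled balls $2B_i$ with $n_i\ge k$. Hence
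\[
\sum_k\int_{\{w_k>\lambda\}}|g_k|^2\le\sum_i\sum_{k\le n_i}\int_{2B_i}|g_k|^2\lesssim\sum_i|B_i|\inf_{B_i}\mathcal C^2\le\int_{\{\mathcal Mw>\lambda\}}\mathcal C^2 .
\]
Integration in $\lambda$ gives $\sum_k\int|g_k|^2w\lesssim\int\mathcal C^2\,\mathcal Mw\lesssim\|\mathcal C\|_q^2$.
\end{proof}

\subsection{The central frequencies}

Let $A_j=F_j(\sqrt L)\psi(\sqrt L)=\sum_MP_M$.

\begin{proposition}\label{prop:central}
Let $\sum_j\|F_j\|_\infty<\infty$. Suppose that \eqref{A} and \eqref{C} hold for all $j$ with $\|(a_j)\|_{\ell^\infty}\le1$, or that \eqref{A} and \eqref{D} hold for all $j$ with $\|(a_j)\|_{\ell^{1/\gamma}}\le1$. Then $\sum_jA_j$ is bounded on $L^q$ with norm $O(1)$. If \eqref{B} holds as well, then
\begin{equation}\label{eq:long}
\Big\|\sum_{j>\ell}A_jf\Big\|_{2^\ell,0}\lesssim2^{-\eps\ell}\|f\|_q\quad\text{for all }\ell\in\N.
\end{equation}
\end{proposition}

\begin{proof}
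We prove both assertions at once. For the first, let $R=0$ and $\ell=0$, and let $j$ range over $\N$. For the second, let $R=2^\ell$, and let $j$ range over $j>\ell$. By approximation, we may assume that only finitely many $j$ occur and that $f$ has only finitely many nonzero pieces $f_m=\chi(2^mU)f$, with $f=\sum_mf_m$. Choose $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and put $\tilde f_m=\tilde\chi(2^mU)f$. Then
\[
\Big\|\Big(\sum_m|f_m|^2\Big)^{1/2}\Big\|_q+\Big(\sum_m\|\tilde f_m\|_q^q\Big)^{1/q}\lesssim\|f\|_q .
\]
Take geometric means of \eqref{A} with \eqref{B} and \eqref{C}, and sum over $M$. This yields
\begin{align}
\|A_jf_m\|_q&\lesssim a_j2^{-\eps(j-m)_+}\|\tilde f_m\|_q,\label{eq:H1}\\
\|A_jf\|_{R,0}&\lesssim a_j2^{-\eps\ell}\|f\|_q,\label{eq:H2}
\end{align}
and, when \eqref{C} is assumed,
\begin{equation}\label{eq:H3}
\|A_jf\|_{0,2^{j+h}}\lesssim a_j2^{-\eps h}\|f\|_q\quad\text{for }0\le h\le j.
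\end{equation}
Central convolutions commute with right translations. So the Littlewood--Paley inequality in $u$ for Hilbert space valued functions gives
\begin{equation}\label{eq:LP}
\Big\|\sum_mg_m\Big\|_{R,0}\lesssim\Big\|\Big(\sum_m\cA_R|g_m|^2\Big)^{1/2}\Big\|_q\quad\text{if }g_m=\tilde\chi(2^mU)g_m .
\end{equation}

\medskip
(1) \textit{The case of \eqref{C}.} Let $g_m=\sum_jA_jf_m$. Apply \eqref{eq:LP}, and then Lemma \ref{lem:Carleson} in $u$ for each fixed $x$. We are left with estimating the $L^q$-norm of
\[
\sup_n\Big(\sum_{m\le n}\cA_R\cZ_{2^n}\Big|\sum_jA_jf_m\Big|^2\Big)^{1/2}.
\]
We split the inner sum into the parts $2j\le n$ and $2j>n$.

For $n\ge2j$, the average $\cZ_{2^n}$ is dominated by $\cZ_{4^j}$ followed by the maximal operator in $u$, which is bounded on $L^{q/2}$. So the first part contributes at most a constant times
\[
\sum_j\Big\|\Big(\sum_m\cZ_{4^j}|A_jf_m|^2\Big)^{1/2}\Big\|_q\lesssim\sum_j2^{-\eps j}\Big\|\Big(\sum_m|f_m|^2\Big)^{1/2}\Big\|_q\lesssim2^{-\eps\ell}\|f\|_q .
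\]
Here we used \eqref{eq:H3} with $h=j$, extended to $\ell^2$-valued functions by Khinchine's inequality.

In the second part, write $n=m+h$ with $h\ge0$. Bound the $\ell^2$-norm in $h$ by the $\ell^1$-norm, and the remaining supremum by an $\ell^q$-norm. The contribution is at most
\begin{equation}\label{eq:second}
\sum_{h\ge0}\Big(\sum_m\Big(\sum_{j:\,2j>m+h}\|A_jf_m\|_{R,2^{m+h}}\Big)^q\Big)^{1/q}.
\end{equation}
Since $m+h-j<j$, the bounds \eqref{eq:mono} and \eqref{eq:H1}--\eqref{eq:H3} show that
\[
\|A_jf_m\|_{R,2^{m+h}}\lesssim\min\big\{2^{-\eps(j-m)_+},\,2^{-\eps\ell},\,2^{-\eps(m+h-j)_+}\big\}\,\|\tilde f_m\|_q .
\]
Now $(j-m)_++(m+h-j)_+\ge\frac12(h+|j-m|)$. After decreasing $\eps$, the minimum is therefore at most $2^{-\eps(\ell+h+|j-m|)}$. Hence \eqref{eq:second} is $O(2^{-\eps\ell}\|f\|_q)$.

\medskip
(2) \textit{The case of \eqref{D}.} By \eqref{D}, we have $\|A_j\chi_0(2^mU)\|_{q\to q}\lesssim a_j2^{-\eps(m-j)}$ for $j\le m\le2j$. Write
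\[
\sum_jA_jf=\sum_jA_j\chi_0(4^jU)f+\sum_mg_m,\qquad g_m=\sum_{j:\,2j>m}A_jf_m .
\]
The first sum is $O(2^{-\eps\ell}\|f\|_q)$ in $L^q$. Using also \eqref{eq:H1} and \eqref{eq:H2}, we get
\[
\|g_m\|_{R,0}\lesssim2^{-\eps\ell}\,\tilde a_m\|\tilde f_m\|_q,\qquad\tilde a_m=\sum_j2^{-\eps|j-m|}a_j .
\]
By \eqref{eq:LP}, Minkowski's inequality, and H\"older's inequality with $1/2=\gamma+1/q$,
\[
\Big\|\sum_mg_m\Big\|_{R,0}\lesssim\Big(\sum_m\|g_m\|_{R,0}^2\Big)^{1/2}\lesssim2^{-\eps\ell}\,\|(\tilde a_m)\|_{\ell^{1/\gamma}}\|f\|_q\lesssim2^{-\eps\ell}\|f\|_q.\qedhere
\]
\end{proof}

\subsection{The spectral scales}

Given a multiplier $F$, let $F^k$ be the even extension of $\eta F(2^{-k}\,\cdot\,)$. Then $F(\sqrt L)=\sum_{k\in\Z}F^k(2^k\sqrt L)$. We may modify $F$ on a null set, since the spectral measure of $L$ is absolutely continuous.

\begin{proposition}\label{prop:spectral}
Suppose that $\sum_j\|F^k_j\|_\infty\lesssim1$ and that \eqref{eq:long} holds for $F^k$, both uniformly in $k$. Then $\|F(\sqrt L)\|_{q\to q}\lesssim1$.
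\end{proposition}

\begin{proof}
It suffices to consider finitely many $k$ and $f\in L^2\cap L^q$. Choose $\tilde\eta\in C_c^\infty(1/2,2)$ equal to $1$ on the support of $\eta$. Put $f_k=\tilde\eta(2^k\sqrt L)f$ and $g_k=F^k(2^k\sqrt L)f_k$. The multiplier theorem of \cite{Ch91,MaMe} gives the Littlewood--Paley inequalities
\[
\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_q\lesssim\|f\|_q,\qquad\Big\|\sum_kg_k\Big\|_q\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_q .
\]
Since $g_k=\psi(2^k\sqrt L)g_k$, Lemma \ref{lem:Carleson} applies, and it remains to estimate $\|\mathcal C\|_q$. For $n=k+\ell$ with $\ell\ge0$, write
\[
g_k=g_{k,\ell}'+g_{k,\ell}'',\qquad g_{k,\ell}'=\sum_{j\le\ell}F^k_j(2^k\sqrt L)f_k .
\]
The multiplier $\sum_{j\le\ell}F_j^k$ is bounded and even, and its Fourier transform is supported in $[-2^{\ell+1},2^{\ell+1}]$. By finite propagation speed, $\cA_{2^n}|g'_{k,\ell}|^2\lesssim\cA_{2^{n+2}}|f_k|^2$. So these terms contribute at most $C(\mathcal M\sum_k|f_k|^2)^{1/2}$ to $\mathcal C$, and this function has $L^q$-norm $O(\|f\|_q)$.

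The remaining terms are treated like \eqref{eq:second}. By a rescaled version of \eqref{eq:long}, they contribute at most
\[
\sum_{\ell\ge0}\Big(\sum_k\|g''_{k,\ell}\|_{2^{k+\ell},0}^q\Big)^{1/q}\lesssim\sum_{\ell\ge0}2^{-\eps\ell}\Big(\sum_k\|f_k\|_q^q\Big)^{1/q}\lesssim\|f\|_q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:char}]
Normalize $[F]_{p,\infty}=1$ if $d_2\ge2$, and $[F]_{p,1/\gamma}=1$ if $d_2=1$. Then
\[
\|F_j^k\|_\infty\lesssim2^{j/q}\|\widehat{F^k}\|_{L^p(I_j)}\lesssim2^{j(1/2-d\gamma)},
\]
which is summable in $j$. By Proposition \ref{prop:HNS}, each $F^k$ satisfies \eqref{B} and, up to a constant, one of the two hypotheses of Proposition \ref{prop:central}. Now apply Proposition \ref{prop:spectral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MH}]
For functions supported in a fixed compact set, the norm of $B^{d\gamma}_{r,\infty}$ controls that of $B^{d\gamma}_{r_1,\infty}$ when $r_1\le r$. After decreasing $r$, we may therefore assume that $r\ge2$ and $\frac1{d_1+1}<\frac{r\gamma}2<\frac12$. Normalize $F$ so that $\|F_j^k\|_r\le2^{-jd\gamma}$ for all $j$ and $k$. By Bernstein's inequality, $\|F_j^k\|_\infty\lesssim2^{j(1/r-d\gamma)}$. This is summable, as $1/r<(d_1+1)\gamma/2<d\gamma$. Propositions \ref{prop:ST}, \ref{prop:central} and \ref{prop:spectral} complete the proof.
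\end{proof}

\section{The necessary condition}\label{sec:nec}

The following proposition completes the proof of Theorem \ref{thm:char}.

\begin{proposition}\label{prop:nec}
On every M\'etivier group and for all $1<p<2$,
\[
[F]_{p,\infty}\lesssim\|F(\sqrt L)\|_{p\to p}.
\]
\end{proposition}

\begin{proof}
By dilation invariance, it suffices to prove
\begin{equation}\label{eq:nec}
T^{(d-1)\gamma}\|\widehat{\eta F}\|_{L^p(I_j)}\lesssim\|F(\sqrt L)\|_{p\to p}.
\end{equation}
For bounded $T$, this follows from $\|F\|_\infty=\|F(\sqrt L)\|_{2\to2}\le\|F(\sqrt L)\|_{p\to p}$. So let $T$ be large, and take $M=C_0T$.

\medskip
(1) \textit{A trace formula.} Let $A\ge1$, and let $\varphi$ be a bounded Borel function with compact support in $(0,\infty)$. The kernel of $\varphi(\sqrt L)\chi_0(AU/L)$ is continuous. Its value at the identity is
\begin{equation}\label{eq:trace}
(2\pi)^{-d_2}\iint\varphi(\sqrt\lambda)\,\chi_0(A|\mu|/\lambda)\,dm^\mu(\lambda)\,d\mu=c_A\int_0^\infty\varphi(\lambda)\lambda^{Q-1}\,d\lambda .
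\end{equation}
Indeed, the left-hand side defines a positive measure in $\varphi$. This measure is homogeneous of degree $Q$, because $U/L$ commutes with the dilations.

We claim that $c_A\sim A^{-d_2}$. The upper bound follows from \eqref{eq:delta} with $\varphi=\mathbf 1_{[1,2]}$. For the lower bound, \eqref{eq:Mehler} gives $\int e^{-\lambda}\,dm^\mu\gtrsim1$ for $|\mu|\le1$. Since $m^\mu([0,\delta])\lesssim\delta^{d_1/2}$, the same is true of the integral over $\lambda\ge\delta$, for some fixed small $\delta$. Now let $\varphi$ increase to $e^{-\lambda^2}$, and restrict the left-hand side of \eqref{eq:trace} to $\lambda\ge\delta$ and $|\mu|\le\delta/A$.

\medskip
(2) \textit{A test function.} For $b\in L^q(I_j)$, let $g=\int b(t)W_t\,dt$. This is the kernel of $(\hat b\psi)(\sqrt L)\chi_0(MU)$. We claim that
\begin{equation}\label{eq:test}
\|g\|_q\lesssim M^{-d_2/p}\,T^{-(d-1)\gamma}\|b\|_q .
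\end{equation}
We interpolate between $q=2$ and $q=\infty$. On the support of $\psi(\sqrt\lambda)\chi_0(M|\mu|)$, we have $\chi_0(M|\mu|/(32\lambda))=1$. So \eqref{eq:trace} gives $\|g\|_2^2\lesssim c_{M/32}\|\hat b\|_2^2$, which is the case $q=2$. The case $q=\infty$ follows from
\begin{equation}\label{eq:timeint}
\sup_{z\in G}\int_{T/2}^{2T}|W_t(z)|\,dt\lesssim T^{-d_2}\,T^{-(d-1)/2}.
\end{equation}

To prove \eqref{eq:timeint}, we may assume by Lemma \ref{lem:basic}(ii) that $z\in D_{5T}$, so that $y$ is bounded. By Lemmas \ref{lem:param}(1) and \ref{lem:nonstat},
\[
|W_t(z)|\lesssim T^{1/2-d_2-d_1/2}\int_{|\theta|\le20/C_0}\big(1+M|\Psi|+M|\nabla_\theta\Psi|^2\big)^{-N}d\theta+T^{-N}.
\]
Note that $\Psi-\langle\theta,\nabla_\theta\Psi\rangle=O(|y|^2)-t^2/(4TM)$. If $|y|$ is smaller than a suitable constant, it follows that $|\Psi|+|\nabla_\theta\Psi|\gtrsim1$, and $W_t(z)=O(T^{-N})$. Otherwise, integrate first in $t$, using that $M|\partial_t\Psi|\sim1$ and that $\nabla_\theta\Psi$ does not depend on $t$. By \eqref{eq:concave}, $|\nabla_\theta\Psi(\theta)-\nabla_\theta\Psi(\theta')|\gtrsim|\theta-\theta'|$. The remaining integral in $\theta$ is thus $O(M^{-d_2/2})$, and \eqref{eq:timeint} follows.

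\medskip
(3) \textit{Duality.} Let $f$ be the kernel of $\eta(\sqrt L)L^{(1-Q)/2}\chi_0(8MU/L)$. By Lemma \ref{lem:basic}(i), $\|f\|_p\lesssim M^{-d_2/q}$. On the support of this multiplier, $\psi(\sqrt\lambda)\chi_0(M|\mu|)=1$. Hence \eqref{eq:trace} gives
\[
\big(F(\sqrt L)f\big)*g\,(0)=c_{8M}\int\eta F\,\hat b\,d\lambda=c_{8M}\int\widehat{\eta F}(t)\,b(t)\,dt .
\]
By H\"older's inequality and \eqref{eq:test}, the left-hand side is bounded by a constant times
\[
M^{-d_2}\,T^{-(d-1)\gamma}\|F(\sqrt L)\|_{p\to p}\|b\|_q .
\]
Since $c_{8M}\sim M^{-d_2}$, we obtain \eqref{eq:nec} by taking the supremum over $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BR}]
By dilation invariance, we may take $s=1$. Let $F(\lambda)=(1-\lambda^2)_+^\delta$. Since $\eta=1$ near $1$, we have $|\widehat{\eta F}(t)|\sim|t|^{-1-\delta}$ for large $|t|$. If $F(\sqrt L)$ is bounded on $L^p$, then Proposition \ref{prop:nec} gives $(d-1)\gamma+1/p-1-\delta\le0$. This says that $\delta\ge d\gamma-1/2$.

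Conversely, suppose that $\delta\ge d\gamma-1/2$. The function $(1-\eta)F$ is a smooth, compactly supported function of $\lambda^2$, so the corresponding operator has a Schwartz kernel \cite{Hu}. The even extension $F^0$ of $\eta F$ satisfies
\[
\|F^0_j\|_2\lesssim2^{-j(\delta+1/2)}\le2^{-jd\gamma}\quad\text{and}\quad\|F_j^0\|_\infty\lesssim2^{-j\delta}.
\]
Here $\delta>0$, because $\gamma\ge1/(d_1+1)$. Proposition \ref{prop:ST} with $r=2$ gives \eqref{A} and \eqref{C} with bounded $a_j$, also when $\gamma=1/(d_1+1)$. By Proposition \ref{prop:central}, $(\eta F)(\sqrt L)$ is bounded on $L^q$, and hence on $L^p$.
\end{proof}

\begin{thebibliography}{MNSS26}

\bibitem[Ch87]{Ch87} M. Christ, \emph{Weak type endpoint bounds for Bochner--Riesz multipliers}, Rev. Mat. Iberoamericana \textbf{3} (1987), 25--31.

\bibitem[Ch91]{Ch91} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. \textbf{328} (1991), 73--81.

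\bibitem[CMS85]{CMS} R. R. Coifman, Y. Meyer, and E. M. Stein, \emph{Some new function spaces and their applications to harmonic analysis}, J. Funct. Anal. \textbf{62} (1985), 304--335.

\bibitem[GS08]{GS} G. Garrig\'os and A. Seeger, \emph{Characterizations of Hankel multipliers}, Math. Ann. \textbf{342} (2008), 31--68.

\bibitem[Heb93]{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. \textbf{65} (1993), 231--239.

\bibitem[HNS11]{HNS} Y. Heo, F. Nazarov, and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. \textbf{206} (2011), 55--92.

\bibitem[Her54]{Herz} C. S. Herz, \emph{On the mean inversion of Fourier and Hankel transforms}, Proc. Nat. Acad. Sci. U.S.A. \textbf{40} (1954), 996--999.

\bibitem[Hu84]{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. \textbf{78} (1984), 253--266.

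\bibitem[LRS14]{LRS} S. Lee, K. M. Rogers, and A. Seeger, \emph{Square functions and maximal operators associated with radial Fourier multipliers}, Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014, 273--302.

\bibitem[LS13]{LS} S. Lee and A. Seeger, \emph{Lebesgue space estimates for a class of Fourier integral operators associated with wave propagation}, Math. Nachr. \textbf{286} (2013), 743--755.

\bibitem[MM24]{MM} A. Martini and D. M\"uller, \emph{An FIO-based approach to $L^p$-bounds for the wave equation on $2$-step Carnot groups: the case of M\'etivier groups}, arXiv:2406.04315.

\bibitem[MMN23]{MMN} A. Martini, D. M\"uller, and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. \textbf{25} (2023), 785--843.

\bibitem[MaMe90]{MaMe} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana \textbf{6} (1990), 141--154.

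\bibitem[Me86]{Me} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, Hyperbolic Equations and Related Topics, Academic Press, 1986, 181--192.

\bibitem[M\"u90]{Mu90} D. M\"uller, \emph{A restriction theorem for the Heisenberg group}, Ann. of Math. \textbf{131} (1990), 567--587.

\bibitem[MNSS26]{MNSS} D. M\"uller, L. Niedorf, A. Seeger, and B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

\bibitem[MSe15]{MuSe} D. M\"uller and A. Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE \textbf{8} (2015), 1051--1100.

\bibitem[MSt94]{MuSt} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. \textbf{73} (1994), 413--440.

\bibitem[Ni23]{Ni23} L. Niedorf, \emph{Restriction type estimates on general two-step stratified Lie groups}, arXiv:2304.12960, version of December 2024.

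\bibitem[Ni24]{Ni24} L. Niedorf, \emph{Spectral multipliers on M\'etivier groups}, arXiv:2412.07920.

\bibitem[PRS11]{PRS} M. Pramanik, K. M. Rogers, and A. Seeger, \emph{A Calder\'on--Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators}, Studia Math. \textbf{202} (2011), 1--15.

\bibitem[SSS91]{SSS} A. Seeger, C. D. Sogge, and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. \textbf{134} (1991), 231--251.

\bibitem[Ta96]{Tao} T. Tao, \emph{Weak-type endpoint bounds for Riesz means}, Proc. Amer. Math. Soc. \textbf{124} (1996), 2797--2805.

\end{thebibliography}

\end{document}
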